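\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\Cub}{C_{ub}(G)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Exact crossed products and Morita equivalence]
{On exact crossed products, Morita equivalence and the Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smallest exact and Morita compatible crossed product of a
locally compact group $G$, on which the reformulated Baum--Connes conjecture is
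based, is the closure of $C_c(G,A)$ in the full crossed product of
$A\otimes\Cub$. We deduce the reformulated conjecture for direct limits of
a-T-menable groups. We also show that it differs from the classical conjecture
even with trivial coefficients: there is a finitely generated group whose
reduced $C^*$-algebra contains a projection of irrational trace, while the trace
is rational on the $K_0$-group that appears in the reformulation.
\end{abstract}
\maketitle

Abadie and Mart\'\i\ P\'erez proved in \cite{am} that a partial action and its
Morita enveloping action have Morita equivalent full crossed products, as was
known for reduced crossed products \cite{env}. So both completions respect
Morita equivalence. Only the full one always respects short exact sequences, and
this defect of the reduced crossed product lies behind the counterexamples in
\cite{hls} to the Baum--Connes conjecture with coefficients. Baum, Guentner and
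Willett \cite{bgw} therefore reformulated the conjecture in terms of the smallest
crossed product $\rtimes_\E$ that has both properties.

This crossed product is defined as an infimum, and to our knowledge neither it
nor its group algebra has been identified for any non-exact group. It was stated
in \cite{minimal} that the smallest exact crossed product is automatically Morita
compatible, and that consequently $\C\rtimes_\E G=C^*_r(G)$. The erratum to that
paper reports a gap in the argument. Our aim is to compute $\rtimes_\E$ for every
locally compact group (Theorem~\ref{thm:main}). We then use the result to prove
the reformulated conjecture for a large class of groups
(Theorem~\ref{thm:limits}), and to show that the two statements just quoted are
false (Theorem~\ref{thm:differ} and Corollary~\ref{cor:morita}).

The group that serves the last purpose violates the classical conjecture with
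trivial coefficients (Theorem~\ref{thm:proj}). Counterexamples to that conjecture
may have been announced elsewhere during 2026. We have not been able to confirm
this, and claim no priority for this consequence taken by itself.

We first fix the terminology, following \cite{bgw}. A $G$-algebra is a
$C^*$-algebra with a continuous action of the locally compact group $G$. A
\emph{crossed product} $\mu$ assigns to each $G$-algebra $A$ a $C^*$-completion
$A\rtimes_\mu G$ of $C_c(G,A)$, whose norm lies between those of $A\rtimes_rG$
and of the full crossed product $A\rtimes G$, in such a way that equivariant
homomorphisms extend to the completions. We write $C^*_\mu(G)=\C\rtimes_\mu G$. A
covariant pair $(\pi,u)$ is \emph{$\mu$-continuous} if $\pi\rtimes u$ factors
through $A\rtimes_\mu G$. The crossed product is \emph{exact} if it preserves
short exact sequences.

Let $\lambda$ denote the left regular representation on $L^2(G)$, and also its
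multiple on $\mh=L^2(G)\otimes\ell^2(\mathbb N)$. Let $\K=\mathcal K(\mh)$ carry
the action $\Ad\lambda$. There is an untwisting isomorphism
$(A\otimes\K)\rtimes G\cong(A\rtimes G)\otimes\K$, under which
$(\pi\otimes\id)\rtimes(u\otimes\lambda)$ corresponds to
$(\pi\rtimes u)\otimes\id$. One calls $\mu$ \emph{Morita compatible} if this
isomorphism descends to the $\mu$-completions for every $A$. By \cite{bgw} there
is a smallest exact and Morita compatible crossed product, and this is $\E$.

Finally, for second countable $G$ and separable $A$, the \emph{$\mu$-assembly
map} is the composition
\[K^{\mathrm{top}}_*(G;A)\to K_*(A\rtimes G)\to K_*(A\rtimes_\mu G).\]
The classical conjecture asserts that it is bijective for $\mu=r$, and the
reformulated one that it is bijective for $\mu=\E$.

\section{Exact crossed products}

Let $C$ be a unital commutative $G$-algebra. As in \cite{bgw}, we denote by
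$A\rtimes_CG$ the closure of $C_c(G,A\otimes1)$ in $(A\otimes C)\rtimes G$. This
defines a crossed product, which inherits Morita compatibility from the full
one. It is also exact. Indeed, let $I$ be an invariant ideal of $A$ with
approximate unit $(e_i)$. Since the full crossed product is exact,
$I\rtimes_CG$ embeds in $A\rtimes_CG$, and any $z\in A\rtimes_CG$ that vanishes
in $(A/I)\rtimes_CG$ lies in $(I\otimes C)\rtimes G$. Then
$z=\lim(e_i\otimes1)z\in I\rtimes_CG$.

Let $\Cub$ be the algebra of bounded continuous functions $f$ on $G$ whose left
translates $tf$ depend norm continuously on $t$. For discrete groups it is
$\ell^\infty(G)$. The corresponding crossed product was considered as a candidate
for $\E$ in \cite{bgw,exotic}. Our main result confirms that it is the right one.

\begin{thm}\label{thm:main}
For every locally compact group $G$ and every $G$-algebra $A$ we have
\[A\rtimes_\E G=A\rtimes_{\Cub}G .\]
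\end{thm}

We need two lemmas. The first concerns the standard form \cite{haa}, which was
applied to the weak containment problem in \cite{memoir}. If $N$ is an abelian
von Neumann algebra with a continuous action of $G$, then $L^2(N)$ is spanned by
the square roots of the normal states $\omega$, and the action is implemented by
the unitary representation $\kappa$ with
$\kappa_t\sqrt\omega=\sqrt{t\omega}$. Here $(t\omega)(f)=\omega(t^{-1}f)$. The
proof adapts Day's convexity argument for invariant means.

\begin{lem}\label{lem:standard}
Let $\rho:\Cub\to N$ be a unital equivariant homomorphism with weakly dense
range. Then the pair $(\rho,\kappa)$ on $L^2(N)$ is $r$-continuous.
\end{lem}
\begin{proof}
For $\phi\in L^1(G)$ write $\phi*f=\int\phi(t)\,tf\,dt$. Let $(\phi_i)$ be an
approximate unit of probability densities, and let
$\tilde\rho:L^\infty(G)\to N$ be a pointwise weak* cluster point of the maps
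$f\mapsto\rho(\phi_i*f)$. It is unital and positive and extends $\rho$, so it is
a $\Cub$-module map. We have $\phi*\tilde\rho(f)=\rho(\phi*f)$ for all
$\phi\in L^1(G)$. These identities determine $\tilde\rho(f)$, so $\tilde\rho$
commutes with translations and with convolutions.

The pair on $L^2(G)$ formed by multiplication operators and $\lambda$ is induced
from evaluation at the identity, so it is $r$-continuous. It is therefore enough
to show that, for each normal state $\omega$ of $N$, the vector state of
$\xi=\sqrt\omega$ on $\Cub\rtimes G$ is a weak* limit of vector states of this
pair.

Fix a compact set $K\subseteq G$, a finite subset $\mathcal F$ of the unit ball
of $\Cub$, and $\epsilon>0$. Choose a probability density $\phi$ with
$\norm{\phi*\omega-\omega}<\epsilon$. Choose a neighbourhood $U$ of the identity
such that $\norm{s\phi-\phi}_1<\epsilon$ and $\norm{\kappa_s\xi-\xi}<\epsilon$ for
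$s\in U$, and a finite set $E$ with $K\subseteq EU$. By the Radon--Nikodym and
Kaplansky theorems, for each $t\in E$ there is $h_t\in\Cub$ with
$0\le h_t\le1$ and $\norm{\omega-\rho(h_t)(\omega+t\omega)}<\epsilon$. The state
$\nu=\omega\circ\tilde\rho$ of $L^\infty(G)$ then satisfies
\begin{equation}\label{eq:day}
\norm{\phi*\nu-\nu}<\epsilon,\qquad
\norm{\nu-h_t(\nu+t\nu)}<\epsilon\quad(t\in E).
\end{equation}
These inequalities say that $\norm{R^{**}\nu}<\epsilon$ for a certain bounded
operator $R$ from $L^1(G)$ to a finite $\ell^\infty$-sum of copies of $L^1(G)$.

Let $\mathcal P$ be the set of probability densities in a given convex weak*
neighbourhood of $\nu$. Then $\nu$ is in the weak* closure of $\mathcal P$. If
$R(\mathcal P)$ missed the open ball of radius $\epsilon$, some functional of norm
one would have real part at least $\epsilon$ on $R(\mathcal P)$, and hence at
$R^{**}\nu$, which is impossible. So there are probability densities $\zeta$
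that satisfy \eqref{eq:day} and are as weak* close to $\nu$ as we wish. Put
$k_t=\sqrt{h_t(1-h_t)}$, and choose such a $\zeta$ with
\[|(\zeta+t\zeta)(fk_t)-(\nu+t\nu)(fk_t)|<\epsilon
\qquad(f\in\mathcal F,\ t\in E).\]

For probability densities $\alpha,\beta$ on any measure space and a function
$0\le h\le1$ we have
\[\big\|\sqrt{\alpha\beta}-\sqrt{h(1-h)}\,(\alpha+\beta)\big\|_1
\le\sqrt{2\norm{\alpha-h(\alpha+\beta)}_1}.\]
This follows from the Cauchy--Schwarz inequality and from
$|\sqrt{c(1-c)}-\sqrt{h(1-h)}|\le\sqrt{|c-h|}$, with $c=\alpha/(\alpha+\beta)$.
Applying it to $(\zeta,t\zeta)$ and to $(\omega,t\omega)$, we get
\[|\pr{f\lambda_t\sqrt\zeta}{\sqrt\zeta}-\pr{\rho(f)\kappa_t\xi}{\xi}|
\le\epsilon+2\sqrt{2\epsilon}\qquad(f\in\mathcal F,\ t\in E).\]
For $s\in U$ we have $\norm{s\zeta-\zeta}_1<3\epsilon$, so
$\norm{\lambda_s\sqrt\zeta-\sqrt\zeta}\le\sqrt{3\epsilon}$. Hence for all $t\in K$
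the same difference is at most $2\epsilon+2\sqrt{2\epsilon}+\sqrt{3\epsilon}$.
This is the required approximation.
\end{proof}

The second lemma is the only place where exactness is used.

\begin{lem}\label{lem:closure}
Let $\mu$ be exact, and let $(\pi,u)$ be a nondegenerate $\mu$-continuous pair
for $A$. If $(\sigma,u)$ is a covariant pair for a $G$-algebra $B$ and
$\sigma(B)\subseteq\pi(A)''$, then $(\sigma,u)$ is $\mu$-continuous.
\end{lem}
\begin{proof}
Let $I$ be the directed set of strong* neighbourhoods of $0$ in $\pi(A)''$. Let
$\tilde A$ be the $G$-algebra of those $(a_i)\in\ell^\infty(I,A)$ that have norm
continuous orbit map and for which $\pi(a_i)$ converges strong*. Taking the limit
defines a representation $q$ of $\tilde A$, and $(q,u)$ is covariant. On
$C_c(G)\odot\tilde A$ the map $q\rtimes u$ is the pointwise strong limit of the
compositions of $\pi\rtimes u$ with the evaluations at $i\in I$. So $(q,u)$ is
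$\mu$-continuous. By exactness, $(\id,u)$ is a $\mu$-continuous pair for the
quotient $q(\tilde A)$.

It remains to see that $\sigma(B)\subseteq q(\tilde A)$. Given $b\in B$,
Kaplansky's theorem provides a bounded net $(a_i)_{i\in I}$ with
$\pi(a_i)\to\sigma(b)$ strong*. Such convergence is uniform on compact sets of
vectors. Thus for $\phi\in C_c(G)$ the net $(\phi*a_i)$ belongs to $\tilde A$ and
has limit $\sigma(\phi*b)$. These elements are dense in $\sigma(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C=\Cub$. We have seen that $\rtimes_C$ is exact and Morita compatible. Let
$\mu$ be any crossed product with these two properties. Take a faithful
nondegenerate representation of $(A\otimes C)\rtimes G$ on a Hilbert space $H$.
It is given by commuting representations $\pi$ of $A$ and $\rho$ of $C$, and a
unitary representation $u$. We must prove that $(\pi,u)$ is $\mu$-continuous.

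Let $N=\rho(C)''$, with the action $\Ad u$. Any two faithful normal
representations of $N$ become unitarily equivalent after a sufficiently large
amplification. So we may assume that $H=L^2(N)\otimes L$, with $N$ acting on the
first factor. Then
\[\pi(A)\subseteq N'=N\mathbin{\bar\otimes}B(L).\]
The representations $u$ and $w=\kappa\otimes1$ implement the same action on $N$,
so $u_tw_t^*\in N'$ for all $t$.

Give $\mathcal K(L\otimes\mh)$ the action $\Ad(1\otimes\lambda)$. By
Lemma~\ref{lem:standard} and the untwisting isomorphism for reduced crossed
products, the pair $(\rho\otimes\id,w\otimes\lambda)$ for
$C\otimes\mathcal K(L\otimes\mh)$ is $r$-continuous, and hence $\mu$-continuous.
The range of $\rho\otimes\id$ generates $N'\mathbin{\bar\otimes}B(\mh)$. This von
Neumann algebra contains the unitary $V$ defined on
$H\otimes\mh=L^2(G,H\otimes\ell^2)$ by
\[(V\eta)(s)=(u_sw_s^*\otimes1)\eta(s),\]
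and we have $V(w_t\otimes\lambda_t)V^*=u_t\otimes\lambda_t$.

Conjugating by $V$, we obtain a $\mu$-continuous pair with unitary part
$u\otimes\lambda$ whose algebra still generates $N'\mathbin{\bar\otimes}B(\mh)$.
Since the latter contains $\pi(A)\otimes\K$, Lemma~\ref{lem:closure} shows that
$(\pi\otimes\id,u\otimes\lambda)$ is a $\mu$-continuous pair for $A\otimes\K$. By
Morita compatibility, $(\pi,u)$ is $\mu$-continuous.
\end{proof}

\begin{cor}
If there is a unital equivariant homomorphism from $\Cub$ to the centre of the
multiplier algebra of $A$, then $A\rtimes_\E G=A\rtimes G$. In particular
$\ell^\infty(G)\rtimes_\E G=\ell^\infty(G)\rtimes G$ for every discrete group.
\end{cor}
\begin{proof}
Multiplication $A\otimes\Cub\to A$ is an equivariant left inverse of
$a\mapsto a\otimes1$.
\end{proof}

\begin{cor}\label{cor:normal}
If $M$ is an amenable normal subgroup of a discrete group $G$, then
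$A\rtimes_\E G=A\rtimes_{\ell^\infty(G/M)}G$.
\end{cor}
\begin{proof}
Averaging over the cosets with an invariant mean on $M$ gives an equivariant
conditional expectation $\ell^\infty(G)\to\ell^\infty(G/M)$. Equivariant
completely positive contractions extend to full crossed products. So
$(A\otimes\ell^\infty(G/M))\rtimes G$ embeds in
$(A\otimes\ell^\infty(G))\rtimes G$.
\end{proof}

\section{A projection of irrational trace}\label{sec:group}

In this section we construct a group $\Gamma=M\rtimes Q$, where $Q$ contains an
expander and $M$ is an elementary abelian $2$-group. We write $\tau$ for the
canonical trace. Spectral projections of expanders inside a group go back to
Gromov and to \cite{hls}. Semidirect products by duals of linear subshifts were
used by Austin \cite{austin} to obtain irrational traces in group von Neumann
algebras. Here the subshift is defined by error correcting codes, which create a
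spectral gap and so place the projection in the $C^*$-algebra.

\begin{thm}\label{thm:proj}
There are a finitely generated group $\Gamma$ and a self-adjoint
$T\in\C[\Gamma]$ whose spectrum in $C^*_r(\Gamma)$ is contained in
$[-92,92]\cup\{102\}$, such that the spectral projection $p\in C^*_r(\Gamma)$ at
$102$ has irrational trace. In particular $[p]$ is not in the range of the
classical assembly map.
\end{thm}

The last assertion follows from the others by a theorem of L\"uck \cite{luck}:
for every discrete group, $\tau$ takes rational values on the range of the
assembly map.

We begin with $Q$. By \cite{lps} there are finite connected $102$-regular graphs
$\Theta_n$, with $N_n$ vertices, girth $\gamma_n\to\infty$ and diameter
$O(\gamma_n)$, such that all eigenvalues of the adjacency matrix $A_n$ other than
the simple eigenvalue $102$ have modulus at most $2\sqrt{101}$. Passing to a
subsequence, we assume that $\gamma_1\ge24$, $\gamma_{n+1}\ge\gamma_n+12$ and
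$N_{n+1}\ge16N_n$. Paths are always without backtracking. By Osajda's theorem
\cite[Theorem 1]{osajda} there are a finite set $S$ and a labelling of the
oriented edges by $S\sqcup S^{-1}$, with inverse labels on opposite orientations,
such that:
\begin{itemize}
\item the edges leaving any vertex have distinct labels;
\item the label of a path of length at least $\gamma_n/12$ in $\Theta_n$ is not
the label of any other path in $\bigsqcup_m\Theta_m$.
\end{itemize}

Let $Q$ be the group generated by $S$ whose relators are the labels of all closed
paths. Its Cayley graph has an edge labelled $s$ from $g$ to $gs$. A \emph{sheet
of type $n$} is a label preserving map from $\Theta_n$ to the Cayley graph. We use
two standard facts of graphical small cancellation theory \cite{gruber,gs}.
First, sheets are isometric embeddings with convex image. Second, every word that
is trivial in $Q$ has a van Kampen diagram whose faces are labelled by simple
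cycles of the $\Theta_n$, and whose interior arcs are pieces, that is, their
labels occur at two different places in $\bigsqcup_m\Theta_m$.

We identify a sheet $\Sigma$ with its image, and write $\gamma_\Sigma$ for its
girth. By the choice of labelling,
\begin{equation}\label{eq:piece}
\text{a path contained in $\Sigma$ and in another sheet has length less than
$\gamma_\Sigma/12$.}
\end{equation}

Choose a vertex $o$, and a spanning tree of the Cayley graph in which all paths
to $o$ are geodesics. Let $v$ be a vertex of a sheet $\Sigma$. By convexity the
tree path from $v$ to $o$ runs inside $\Sigma$ up to some vertex $v'$, and does
not meet $\Sigma$ again. We call $v'$ an \emph{entry} of $\Sigma$, and say that
$v$ is \emph{deep} in $\Sigma$ if $d(v,v')\ge\gamma_\Sigma/12$.

\begin{lem}\label{lem:sheets}
For any choice of $o$ and of the tree, the following hold.
\begin{enumerate}
\item A vertex is deep in at most one sheet.
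\item Every edge outside the tree lies in a sheet in which both its endpoints are
deep.
\item Two entries of a sheet $\Sigma$ are at distance less than
$\gamma_\Sigma/12$.
\item For each $\Sigma$ in a finite nonempty family of sheets, let $D_\Sigma$ be a
set of vertices of $\Sigma$ not contained in any ball of $\Sigma$ of radius
$\gamma_\Sigma/4$. Then some vertex of $\bigcup D_\Sigma$ lies in only one member
of the family, and is deep in that member.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion follows from \eqref{eq:piece}.

For the next two, consider a simple cycle made of two tree paths descending from
a vertex $z$, which we call its legs, and a path $\sigma$ joining their other
ends. A diagram for this cycle as above is a disc. If it has at least two faces,
Greendlinger's lemma \cite[Chapter V]{ls} gives two faces, each bounded by one
exterior arc and at most three interior arcs. At most one of the two exterior
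arcs has $z$ in its interior. So, whatever the number of faces, there is a simple
cycle $f$ in some sheet that shares with our cycle a path of length greater than
$3|f|/4$ not having $z$ in its interior. Let $\ell_1,\ell_2$ be the lengths of
the parts of this path in the legs, and $\ell_0$ the length of its part in
$\sigma$. As the legs are geodesics,
\[\ell_0+\ell_1+\ell_2>3|f|/4,\qquad\ell_1,\ell_2\le|f|/2 .\]
If $\ell_1$ and $\ell_2$ are both positive, the path contains $\sigma$.

For (2), let $\sigma$ be the given edge. Then $\ell_0\le1$, so
$\ell_1,\ell_2>|f|/4-1\ge|f|/12$. The sheet of $f$ has the required property.

For (3), let $\sigma$ be a geodesic in $\Sigma$ between two distinct entries. The
legs meet $\Sigma$ only at their ends, so the cycle is simple. Since
$\ell_0\le|f|/2$, the cycle $f$ contains an edge of a leg, and so its sheet is not
$\Sigma$. By \eqref{eq:piece} we get $\ell_0<|f|/12$, which forces
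$\ell_1,\ell_2>0$. Thus $\sigma$ lies in two sheets, and \eqref{eq:piece} applies
to it.

For (4), take $v\in\bigcup D_\Sigma$ at maximal distance from $o$. Suppose that
$v$ lies in a member $\Sigma$ without being deep in it. For every $u\in D_\Sigma$
we have, by (3),
\[d(u,u')=d(o,u)-d(o,u')\le d(o,v)-d(o,v')+d(u',v')<\gamma_\Sigma/6 .\]
Then $d(u,v')<\gamma_\Sigma/4$ for all $u\in D_\Sigma$, against the hypothesis. So
$v$ is deep in every member that contains it, and (1) ends the proof.
\end{proof}

We now define $M$. Call \emph{star} a subset of $S\sqcup S^{-1}$ with $102$
elements. Fix a multiple $b\ge24$ of $8$ such that there are at most $2^{b/4}$
stars, and identify the stars with distinct nonzero vectors of
$\mathbb A=\mathbb F_2^b$. Let $a_n\in\mathbb A^{\Theta_n}$ assign to each vertex
the set of labels of the edges leaving it. Orthogonal complements refer to the
standard bilinear form over $\mathbb F_2$.

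\begin{lem}\label{lem:codes}
There are linear subspaces $W_n\subseteq\mathbb A^{\Theta_n}$ containing $a_n$
such that:
\begin{enumerate}
\item for every $w\in W_n\setminus\{a_n\}$, fewer than half of the values of $w$
are stars;
\item every nonzero element of $W_n^\perp$ is supported on more than $N_n/8$
vertices.
\end{enumerate}
\end{lem}
\begin{proof}
Write $N=N_n$. Let $W_n$ be spanned by $a_n$ and by $bN/4$ independent uniformly
distributed vectors. There are fewer than $2^{1+bN/4}$ linear combinations that
involve one of the random vectors. Each is uniformly distributed, so at least
half of its values are stars with probability at most $2^N(2^{-3b/4})^{N/2}$.
Hence (1) fails with probability at most $2^{1+N-bN/8}$.

There are at most $2^{N+bN/8}$ nonzero vectors supported on at most $N/8$
vertices. Each is orthogonal to all the random vectors with probability
$2^{-bN/4}$. Hence (2) fails with probability at most $2^{N-bN/8}$. The sum of
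the two bounds is less than one.
\end{proof}

Transport $W_n$ to a subspace $W_\Sigma\subseteq\mathbb A^\Sigma$ for each sheet
$\Sigma$ of type $n$, and put
\[X=\{x\in\mathbb A^Q:\ x|_\Sigma\in W_\Sigma\text{ for every sheet }\Sigma\}.\]
This is a compact abelian group, on which $Q$ acts by $(qx)(g)=x(q^{-1}g)$. Its
dual is
\[M=\Big(\bigoplus_Q\mathbb A\Big)\Big/\sum_\Sigma W_\Sigma^\perp .\]
The group $\Gamma=M\rtimes Q$ is generated by $S$ and $b$ further elements, and
$C^*_r(\Gamma)=C(X)\rtimes_rQ$.

\begin{lem}\label{lem:onto}
For every sheet $\Sigma$ the restriction map $X\to W_\Sigma$ is surjective.
\end{lem}
\begin{proof}
By duality we must show that an element of $\sum_{\Sigma'}W_{\Sigma'}^\perp$
supported in $\Sigma$ belongs to $W_\Sigma^\perp$. It is enough to see that a
nonempty finite sum $c$ of nonzero vectors $c_{\Sigma'}\in W_{\Sigma'}^\perp$,
over distinct sheets $\Sigma'\ne\Sigma$, is never supported in $\Sigma$.

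In $\Theta_n$ a ball of radius $\lfloor\gamma_n/4\rfloor+1$ is a ball of the
$102$-regular tree, so a ball of radius $\gamma_n/4$ has at most $N_n/8$
vertices. We can therefore apply Lemma~\ref{lem:sheets}(4) to the supports of the
$c_{\Sigma'}$, choosing $o$ in $\Sigma$. We obtain a vertex $v$ with $c(v)\ne0$
that is deep in some $\Sigma'\ne\Sigma$. If $v$ belonged to $\Sigma$, its whole
tree path would lie in $\Sigma$, contradicting \eqref{eq:piece}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
For $x\in X$ let $\pi_x$ be the representation of $C(X)\rtimes_rQ$ on $\ell^2(Q)$
given by
\[\pi_x(f)\delta_g=f(g^{-1}x)\delta_g,\qquad\pi_x(u_q)\delta_g=\delta_{gq^{-1}} .\]
The direct sum of the $\pi_x$ is faithful, and
$\tau(z)=\int_X\pr{\pi_x(z)\delta_e}{\delta_e}\,dx$, where $dx$ is the Haar
probability measure. For $s\in S\sqcup S^{-1}$ let $e_s\in C(X)$ be the indicator
function of the set of $x$ for which $x(e)$ is a star containing $s$. It is
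locally constant, so it belongs to $\C[M]$. Define
\[T=\sum_{s\in S\sqcup S^{-1}}e_s\,u_s\,e_{s^{-1}} .\]
Then $\pi_x(T)$ is the adjacency operator of a subgraph $Y_x$ of the Cayley graph.
The edge labelled $s$ from $g$ to $gs$ belongs to $Y_x$ exactly when $x(g)$ and
$x(gs)$ are stars containing $s$ and $s^{-1}$ respectively. All degrees in $Y_x$
are at most $102$.

Call a sheet $\Sigma$ of type $n$ \emph{active} for $x$ if $x|_\Sigma=a_n$. An
active sheet is a connected component of $Y_x$. So $\pi_x(T)$ is the direct sum
of copies of the matrices $A_n$, one for each active sheet, and of the adjacency
operator $T'$ of the rest of $Y_x$.

To estimate $T'$, split its edges according to whether they belong to the
spanning tree. Those that do form a forest of degree at most $102$, whose
adjacency operator has norm at most $2\sqrt{101}$. By Lemma~\ref{lem:sheets}(2),
each of the others lies in a sheet $\Sigma$, necessarily inactive, and has both
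endpoints in the set
\[U_\Sigma=\{v\in\Sigma:\ v\text{ is deep in }\Sigma\text{ and }x(v)
\text{ is a star}\}.\]
The sets $U_\Sigma$ are pairwise disjoint by Lemma~\ref{lem:sheets}(1). If
$\Sigma$ is inactive and of type $n$, then $|U_\Sigma|<N_n/2$ by
Lemma~\ref{lem:codes}(1). So the compression of $A_n$ to $U_\Sigma$ has norm at
most $102\,|U_\Sigma|/N_n+2\sqrt{101}\le51+2\sqrt{101}$. Deleting edges does not
increase the norm of an adjacency operator. Therefore
\[\norm{T'}\le51+4\sqrt{101}<92 .\]
This holds for every $x$, and proves the assertion about the spectrum.

It follows also that $\pi_x(p)$ is the projection onto the closed span of the
indicator functions of the active sheets. Thus
$\pr{\pi_x(p)\delta_e}{\delta_e}$ equals $1/N_n$ if $e$ lies in an active sheet
of type $n$, and is zero if $e$ lies in no active sheet. Exactly $N_n$ sheets of
type $n$ contain $e$, and by Lemma~\ref{lem:onto} each of them is active with
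probability $1/|W_n|$. Hence
\[\tau(p)=\sum_{n\ge1}2^{-\dim W_n}.\]
By Lemma~\ref{lem:codes}(2), $W_n$ projects onto any $\lfloor N_n/8\rfloor$
coordinates, so $b\lfloor N_n/8\rfloor\le\dim W_n\le bN_n$. Then
$\dim W_{n+1}\ge2\dim W_n$. The binary expansion of $\tau(p)$ is thus not
eventually periodic.
\end{proof}

\section{Crossed products by discrete groups}

We finish with two applications of Theorem~\ref{thm:main}. Both rest on the
following observation. Let $G$ be the direct limit of a sequence of discrete
groups $G_k$, with connecting maps that need not be injective. For any
$G$-algebra $B$ we have $B\rtimes G=\varinjlim B\rtimes G_k$, since the two sides
have the same representations. Taking $B=A\otimes C$ and passing to subalgebras,
we get
\begin{equation}\label{eq:limit}
A\rtimes_CG=\varinjlim A\rtimes_CG_k
\end{equation}
for every unital commutative $G$-algebra $C$.

\begin{thm}\label{thm:limits}
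Let $G$ be the direct limit of a sequence of countable a-T-menable groups $G_k$.
Then for every separable $G$-algebra $A$ the maps
\[K^{\mathrm{top}}_*(G;A)\to K_*(A\rtimes G)\to K_*(A\rtimes_\E G)\]
are bijective. In particular $G$ satisfies the reformulated Baum--Connes
conjecture with all coefficients.
\end{thm}
\begin{proof}
By \cite{hk}, each $G_k$ is $K$-amenable and its full assembly maps are bijective.

The assertion about the first map is essentially in \cite{bel}; we recall an
argument. By \cite{mn} there are a separable $G$-algebra $\tilde A$ whose full
assembly map is bijective, and an element $d\in KK^G(\tilde A,A)$ that becomes
invertible on restriction to each finite subgroup. Any element with this last
property induces an isomorphism on $K_*^{\mathrm{top}}$. The pull-back of $d$ to
$G_k$ has the same property, so it induces an isomorphism
$K_*(\tilde A\rtimes G_k)\to K_*(A\rtimes G_k)$. In the limit, $d$ induces an
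isomorphism $K_*(\tilde A\rtimes G)\to K_*(A\rtimes G)$, and the assertion follows
by naturality.

For the second map put $C=\ell^\infty(G)$. We use the following result of
\cite{exotic}. Suppose that a crossed product for a $K$-amenable group carries
the inclusion of each corner, defined by an invariant multiplier projection, to
an injective map. Then the quotient map from the full crossed product onto it is
a $KK$-equivalence for all separable algebras. The crossed product $\rtimes_C$
inherits the hypothesis from the full one. So
$K_*(A\rtimes G_k)\to K_*(A\rtimes_CG_k)$ is bijective for every $k$. Now apply
\eqref{eq:limit} and Theorem~\ref{thm:main}.
\end{proof}

The second application concerns the group of Section~\ref{sec:group}. Each of the
two parts below implies that $C^*_\E(\Gamma)\ne C^*_r(\Gamma)$, and their proofs
are independent.

\begin{thm}\label{thm:differ}
Let $\Gamma$, $T$ and $p$ be as constructed in Section~\ref{sec:group}.
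\begin{enumerate}
\item The spectrum of $T$ in $C^*_\E(\Gamma)$ contains $[92,102]$.
\item The trace $\tau$ takes rational values on $K_0(C^*_\E(\Gamma))$. Hence $[p]$
is not in the range of $K_0(C^*_\E(\Gamma))\to K_0(C^*_r(\Gamma))$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $C=\ell^\infty(Q)$ and $B=C(X)\otimes C$. By Corollary~\ref{cor:normal},
\[C^*_\E(\Gamma)=\C\rtimes_C\Gamma\subseteq C\rtimes\Gamma=B\rtimes Q .\]

(1) Let $A_n(\theta)$ be the Hermitian matrix obtained from $A_n$ by giving weight
$e^{i\theta}$ to the oriented edges labelled in $S$, and weight $e^{-i\theta}$ to
their opposites. Its largest eigenvalue is $102$ for $\theta=0$ and at most
$2\sqrt{101}$ for $\theta=\pi$. Given $r\in[92,102]$, we can thus choose
$\theta_n$ such that $r$ is an eigenvalue of $A_n(\theta_n)$.

Choose sheets $\Sigma_n$ of type $n$ with $d(\Sigma_n,\Sigma_m)\ge n+m$ for
$n\ne m$. By Lemma~\ref{lem:onto} there are $x_n\in X$ for which $\Sigma_n$ is
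active. Extend $\pi_{x_n}$ to a representation $\pi_n$ of $B\rtimes Q$ by setting
$\pi_n(h)\delta_g=h(g^{-1})\delta_g$ for $h\in C$. Let $y\in C$ be the indicator
function of $\bigcup_n\Sigma_n^{-1}$. For each $z\in yC_c(Q,B)y$ and all large
$n$, the subspace $\ell^2(\Sigma_n)$ reduces $\pi_n(z)$. Let $\Phi_n(z)$ be the
corresponding block, with its $(g,g')$ entry multiplied by the product of the
weights along the shortest path from $g$ to $g'$ in $\Sigma_n$.

The nonzero entries occur at distances bounded independently of $n$, the sheets
are isometrically embedded, and their girths tend to infinity. So $\Phi_n(z)$ is
well defined for large $n$, and the $\Phi_n$ define a *-homomorphism
\[\Phi:yC_c(Q,B)y\to\prod_nB(\ell^2(\Sigma_n))\Big/\bigoplus_nB(\ell^2(\Sigma_n)).\]
Its domain is the algebraic crossed product of the partial action obtained by
restriction to the ideal $yB$. The enveloping action is the action on the
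invariant ideal generated by $y$. By \cite[Theorem 1.1]{am}, the maximal
$C^*$-norm of the domain is therefore the restriction of the norm of
$B\rtimes Q$. So $\Phi$ is contractive for this norm.

Since $\Sigma_n$ is a component of $Y_{x_n}$, for every polynomial $f$ and all
large $n$ we have $\Phi_n(yf(T)y)=f(A_n(\theta_n))$. Hence
$|f(r)|\le\norm{f(T)}_\E$ for all $f$, and $r$ belongs to the spectrum of $T$.

(2) Let $Q_m$ be the group generated by $S$ with the relators coming from
$\Theta_1,\dots,\Theta_m$, and let $\Gamma_m=M\rtimes Q_m$. Then
$\Gamma=\varinjlim\Gamma_m$. Each $Q_m$ is torsion-free and hyperbolic
\cite{gruber}, so it satisfies the classical conjecture with coefficients
\cite{laf}. This property passes to subgroups and to extensions with amenable
kernel \cite{ce}, so it holds for $\Gamma_m$ and its subgroups.

Fix $k\le m$, and let $J$ be the kernel of $Q_k\to Q_m$. We claim that $J$ is a
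direct limit of free groups. It is the fundamental group of the complex obtained
from the Cayley graph of $Q_m$ by attaching a cone over each sheet of type at
most $k$. So it suffices to show that a finite connected subcomplex $Z$, made of a
graph and some whole cones, has free fundamental group.

Lemma~\ref{lem:sheets} holds for $Q_m$ with the same proof, and no cycle of a
sheet $\Sigma$ fits in a ball of radius $\gamma_\Sigma/4$. If $Z$ contains some
cone, part (4) of that lemma shows that there is a coned sheet $\Sigma$ of $Z$ in
which the edges shared with the other coned sheets of $Z$ contain no cycle.
Extend these edges to a spanning tree of $\Sigma$. Remove from $Z$ the open cone
over $\Sigma$ and the edges of $\Sigma$ outside this tree. By van Kampen's theorem
the fundamental group is unchanged. Repeating this we arrive at a graph, which
proves the claim.

The kernel of $\Gamma_k\to Q_m$ is $H=M\times J$. By the claim it is a direct limit
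of a-T-menable groups, so its full assembly map is bijective by
Theorem~\ref{thm:limits}. Its reduced assembly map is bijective too, because
$H\subseteq\Gamma_k$. Hence $C^*(H)\to C^*_r(H)$ induces an isomorphism in
$K$-theory.

Let $D_m$ be the completion of $\C[\Gamma_k]$ with respect to all representations
induced from $H$. The algebras $D_m$ and $C^*_r(\Gamma_k)$ are the reduced twisted
crossed products of $C^*(H)$ and $C^*_r(H)$ by $Q_m$. After stabilization they
become ordinary reduced crossed products, compatibly with the quotient map
\cite{pr}. For a torsion-free group, an equivariant homomorphism that is an
isomorphism in $K$-theory is also one in $K_*^{\mathrm{top}}$ \cite{ceo}. The
conjecture for $Q_m$ therefore gives
\begin{equation}\label{eq:D}
K_0(D_m)\xrightarrow{\ \cong\ }K_0(C^*_r(\Gamma_k)).
\end{equation}

A representation induced from $H$ is part of a covariant pair for
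$\ell^\infty(Q_m)\supseteq C$. So $D_m$ is a quotient of $\C\rtimes_C\Gamma_k$.
Moreover the representation of $\Gamma_k$ on $\ell^2(\Gamma_m)$ is induced from
$H$, so the canonical trace of $\Gamma_m$ defines a trace $\tau_m$ on $D_m$. As
$m\to\infty$, the states $\tau_m$ converge pointwise to $\tau$ on $\C[\Gamma_k]$,
and hence on $\C\rtimes_C\Gamma_k$ and on $C^*(\Gamma_k)$.

By \eqref{eq:limit}, any element of $K_0(C^*_\E(\Gamma))$ comes from some
$\xi\in K_0(\C\rtimes_C\Gamma_k)$. As $\Gamma_k$ satisfies the classical
conjecture, there is $\eta\in K_0(C^*(\Gamma_k))$ in the range of the full assembly
map that has the same image as $\xi$ in $K_0(C^*_r(\Gamma_k))$. By \eqref{eq:D},
$\xi$ and $\eta$ have the same image in $K_0(D_m)$ for every $m\ge k$. So
$\tau_m(\xi)=\tau_m(\eta)$, and in the limit $\tau(\xi)=\tau(\eta)$. The full
assembly map is natural for group homomorphisms \cite{mv}, so the image of $\eta$
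in $K_0(C^*_r(\Gamma))$ is in the range of the assembly map of $\Gamma$. By
\cite{luck}, $\tau(\eta)$ is rational.
\end{proof}

\begin{cor}\label{cor:morita}
No exact and Morita compatible crossed product for $\Gamma$ has group algebra
$C^*_r(\Gamma)$. The smallest exact crossed product for $\Gamma$ is not Morita
compatible.
\end{cor}
\begin{proof}
The first assertion holds because $C^*_\E(\Gamma)\ne C^*_r(\Gamma)$. For the
second, complete $C_c(\Gamma,A)$ with respect to all covariant pairs whose unitary
part is weakly contained in the regular representation. This is an exact crossed
product \cite{bgw}, and its group algebra is $C^*_r(\Gamma)$. So the smallest
exact crossed product has group algebra $C^*_r(\Gamma)$ as well.
\end{proof}

\begin{rem}
Theorem~\ref{thm:differ} shows that the trace obstruction of
Theorem~\ref{thm:proj} disappears in the reformulated conjecture. We do not know
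whether that conjecture holds for $\Gamma$.
\end{rem}

\end{document}
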